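\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ra}{\mathrm{rank}}
\newcommand{\sel}{\mathrm{select}}
\newcommand{\acc}{\mathrm{access}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\polylog}{polylog}

\begin{document}
\title{Dynamic Sequences with Polylogarithmic Redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how tightly a string $S$ of length $n$ over an alphabet of size $\sigma$ can be stored if it must support $\acc$, $\ra$, $\sel$, and insertions and deletions at arbitrary positions. Known solutions with polylogarithmic operation time exceed the entropy of $S$ by $n/\polylog n$ bits or more, even for $\sigma=2$. We show that $\polylog n$ extra bits are enough. Our data structure stores a binary string in $nH_0+\polylog n$ bits and performs every operation, including moving a substring of any length, in $\polylog n$ worst-case time. It is deterministic, it uses no look-up tables, and its workspace is included in the bound. For an arbitrary alphabet we support queries, insertions and deletions in $nH_0+\sigma\polylog n$ bits or in $n\log\sigma+\polylog n$ bits; for constant $\sigma$ and $k$ we achieve $nH_k+\polylog n$ bits. We also obtain the optimal worst-case time $O(\log n/\log\log n)$ with redundancy $O(n/2^{\log^{\alpha}n})$, for a constant $\alpha>0$ and all $\sigma\le 2^{\log^{\alpha}n}$. These results answer a question of Kuszmaul, Liang, and Zhou.
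\end{abstract}

\section{Introduction}
A dynamic sequence is a string $S[1..n]$ over an alphabet of $\sigma$ symbols in which a symbol can be inserted or deleted at any position. It has to answer three kinds of queries:\\
- $\acc(i,S)$ is the symbol $S[i]$;\\
- $\ra_a(i,S)$ is the number of occurrences of $a$ in $S[1..i]$;\\
- $\sel_a(i,S)$ is the position of the $i$-th occurrence of $a$.\\
Dynamic sequences underlie compressed representations of text collections, trees, and graphs. Their space usage is compared with the empirical entropy\footnote{If $a$ occurs $n_a$ times, then $nH_0(S)=\sum_a n_a\log(n/n_a)$. Further, $nH_k(S)=\sum_A|S_A|H_0(S_A)$, where $A$ ranges over the strings of length $k$ and $S_A$ lists the symbols that follow the occurrences of $A$. Logarithms are binary.} of $S$, and the excess is called the \emph{redundancy}.

The query time is well understood. Fredman and Saks~\cite{FS89} proved that it is $\Omega(\log n/\log\log n)$ if updates take polylogarithmic time. A series of results~\cite{MN08,HM10,NS14,NN14} led to the data structure of Munro and Nekrich~\cite{MN15}, which attains this time in the worst case for all operations and uses $nH_k+o(n\log\sigma)$ bits.

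Much less is known about the redundancy. Li, Liang, Yu, and Zhou~\cite{LLYZ23} made the encodings of P\u{a}tra\c{s}cu~\cite{Pat08} dynamic. They obtained redundancy $O(n/2^{\log^{0.199}n})$ for a binary string whose bits can be \emph{replaced}; with insertions and deletions, their bound is $O(n(\log\log n)^9/\log^2n)$. Kuszmaul, Liang, and Zhou~\cite{KLZ25} went below $n/\polylog n$ for sparse sets of integers, with amortized expected time bounds. Other recent work on sets and arrays~\cite{Dom26,BHKLZ26} also concerns updates that do not shift positions. Kuszmaul et al.\ left open whether a sequence with insertions and deletions can have very low redundancy and remain efficient. To our knowledge, no solution with polylogarithmic time and redundancy $n/\log^{\omega(1)}n$ was known, even for $\acc$ queries alone.

The obstacle is easy to describe. Existing data structures cut $S$ into pieces that are short enough to be rewritten during an update. There are at least $n/\polylog n$ pieces, and each has a memory address and a boundary. Both depend on the history of updates, so the bits spent on them are wasted.

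In this paper we remove both costs and reduce the redundancy to $\polylog n$ bits. All our data structures are deterministic and all time bounds are worst-case. Table~\ref{tab:results} compares them with previous work. As a special case, an array of $n$ words can be kept in $n+\polylog n$ words so that reading, inserting, deleting, and moving a subarray take polylogarithmic time.

\begin{table}[tb]
\centering
\resizebox{\textwidth}{!}{
\begin{tabular}{|l|l|c|c|}\hline
Ref. & Space & Alphabet & Queries and updates\\ \hline\hline
\cite{HM10,NS14} & $nH_0+o(n\log\sigma)$ & any & $O((1+\log\sigma/\log\log n)\lambda)$\\ \hline
\cite{NN14} & $nH_0+o(n\log\sigma)$ & any & $O(\lambda)$, amortized updates\\ \hline
\cite{MN15} & $nH_k+o(n\log\sigma)$, $k=o(\log_\sigma n)$ & any & $O(\lambda)$\\ \hline
\cite{LLYZ23} & redundancy $O(n(\log\log n)^9/\log^2n)$ & $O(1)$ & $O(\lambda)$\\ \hline\hline
Theorem~\ref{thm:binary} & $nH_0+\polylog n$ & $2$ & $\polylog n$, also for moves\\ \hline
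Theorem~\ref{thm:sigma} & $nH_0+\sigma\polylog n$ & any & $\polylog n$\\ \hline
Theorem~\ref{thm:sigma} & $n\log\sigma+\polylog n$ & any & $\polylog n$\\ \hline
Theorem~\ref{thm:hk} & $nH_k+\polylog n$, $k=O(1)$ & $O(1)$ & $\polylog n$\\ \hline
Theorem~\ref{thm:opt} & $nH_0+O(n/2^{\log^\alpha n})$ & $\le2^{\log^\alpha n}$ & $O(\lambda)$\\ \hline
Theorem~\ref{thm:opt} & $nH_k+O(n/2^{\log^\alpha n})$, $k=O(1)$ & $O(1)$ & $O(\lambda)$\\ \hline
\end{tabular}}
\caption{Sequences with insertions and deletions. Here $\lambda=\log n/\log\log n$ and $\alpha>0$ is a constant. Additive terms of order $\sigma\polylog n$ are omitted from the earlier results. The new results are shown for a length $n$ proportional to the capacity $N$.}
\label{tab:results}
\end{table}

Polylogarithmic redundancy cannot be combined with time $O(\log n/\log\log n)$. A binary string of length $n$ with $m=\sqrt n$ ones is a dictionary on $m$ keys, and such a dictionary needs $\Omega(\log(m/r))$ time per operation if its redundancy is $r<m$~\cite[Theorem 1.2]{LLYZ23b}. So the time in Theorem~\ref{thm:binary} must be $\Omega(\log n)$. The exponents hidden in our $\polylog$ bounds are large, and we make no attempt to reduce them. We also do not improve on~\cite{MN15} for growing $k$, or for optimal time on very large alphabets.

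Section~\ref{sec:tools} gives table-free versions of two known tools, the adapters of~\cite{LLYZ23} and the spillover representation of~\cite{Pat08}. In Section~\ref{sec:keys} we use them to store a function whose domain is kept elsewhere. Section~\ref{sec:memory} removes the cost of addresses. There we build a memory whose parts can be split and joined, and in which the pointer to a node is the data held by that node. Section~\ref{sec:binary} removes the cost of boundaries. There we keep a balanced tree on the string whose shape is itself a part of the encoding. Kuszmaul et al.~\cite{KLZ25} showed, for randomized treaps on sets of integers, that a shape determined by the data need not cost space, and content-dependent parsing of strings was used by Mehlhorn et al.~\cite{MSU97}. Our tree is not determined by the string. In both sections we allow history-dependent choices where the data is locally compressible, and the compression pays for them. This is what makes the bounds deterministic. Sections~\ref{sec:sigma} and~\ref{sec:opt} derive the remaining results.

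\section{Encoding Tools}
\label{sec:tools}
We are given an upper bound $N$ on the length of the string. We use a word RAM with words of $\Theta(\log N)$ bits, and $\sigma\le N^{O(1)}$. The space usage is the length of the prefix of memory that is in use, during operations as well as between them. A procedure is \emph{fast} if it is deterministic and takes $\polylog N$ worst-case time, and \emph{few} means at most $\polylog N$. The first $\polylog N$ bits of memory hold the workspace and everything that we say is stored \emph{explicitly}.

Until the end of Section~\ref{sec:binary} we assume that $N$ is a sufficiently large power of two and that $n+2\le N$. A \emph{cell} consists of $\beta=\gamma\log N$ bits, where the integer constant $\gamma\ge4$ is fixed in Lemma~\ref{lem:blocks}.

The first lemma is a variant of the two-way adapter of Li et al.~\cite{LLYZ23}.

\begin{lemma}
\label{lem:adapter}
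For all $\ell_0,\ell_1\le N^{O(1)}$ there is a bijection that interleaves two arrays of $\ell_0$ and $\ell_1$ cells into one array of $\ell_0+\ell_1$ cells. The bijection and its inverse can be evaluated fast. When one of the two arrays gains or loses its last cell, $O(\log N)$ cells change their images, and they can be listed fast.
\end{lemma}
\begin{proof}
Number the cells of the first array $-1,-2,\ldots$ and those of the second $0,1,\ldots$. We must match the integer intervals $A=[-\ell_0,\ell_1)$ and $B=[0,\ell_0+\ell_1)$. Fix $J=O(\log N)$ so that $2^J$ exceeds all possible lengths. The residue classes modulo $2^j$, for $0\le j\le J$, form a binary tree. The \emph{excess} of a class is the number of its elements in $A$ minus the number in $B$. It is easy to compute, and it lies in $\{-1,0,1\}$ because $A$ and $B$ are intervals of equal length.

We process the classes bottom-up. If a class has an unmatched element of $A$ and an unmatched element of $B$, we match them. By induction, a class of excess $0$ is left with no unmatched element, and any other class with exactly one. The root has excess $0$, so the matching is perfect. The element left over by a class is found by descending through classes of nonzero excess. To find the partner of an element, we climb from its leaf to the first class of excess $0$ and descend on the other side.

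An update adds or removes one element of $A$ and one of $B$. Only pairs formed at the $O(\log N)$ classes containing these elements can change, and we find these pairs by descending from each such class.
\end{proof}

We will nest these bijections. Attach arrays to the leaves of a binary tree of depth $O(\log N)$, let every inner node interleave the arrays of its children, and store only the array of the root. If the lengths are known, any cell can be accessed fast. Suppose that the lengths change at few nodes, by $O(1)$ at each. If a cell gets a new address, then Lemma~\ref{lem:adapter} lists it at the lowest node where its old and new images differ. We trace all listed cells down to their leaves, compute their old and new addresses, read all of them, and then write all of them. This fast procedure will be called \emph{relocation}. In particular, by storing the lengths we can keep $t$ growing and shrinking arrays in one memory with $O(t\log N)$ extra bits. We do so whenever a data structure has several components.

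Following P\u{a}tra\c{s}cu~\cite{Pat08}, we represent a string of $s$ bits with $c$ ones by $\ell(s,c)$ cells and one integer in $[0,K(s,c))$, called the \emph{spill}. The next lemma combines two such representations.

\begin{lemma}
\label{lem:spill}
There are fast computable integers $\ell(s,c)\ge0$ and $1\le K(s,c)\le2^{2\beta}$, for $0\le c\le s\le N$, such that $K(s,c)=1$ for $s\le1$,
\begin{equation}
\label{eq:ell}
\beta\,\ell(s,c)\le\log\tbinom sc\le\beta\,\ell(s,c)+2\beta,
\end{equation}
and the following holds whenever $(s,c)=(s_0,c_0)+(s_1,c_1)$. The number $e=\ell(s,c)-\ell(s_0,c_0)-\ell(s_1,c_1)$ is non-negative. Any two spills $\xi_i<K(s_i,c_i)$ can be encoded fast as a spill $\xi<K(s,c)$ and the contents of $\min(e,4)$ cells. Given $s_0$, $s_1$, $c$, and $\xi$, we can compute $c_0$ fast. Given also the contents of these cells, we can compute $\xi_0$ and $\xi_1$ fast.
\end{lemma}
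\begin{proof}
Call $(s,c)$ \emph{small} if $\binom sc\le2^\beta$. This implies $\min(c,s-c)\le\beta$, so it can be tested fast. For a small pair we set $K=\binom sc$ and $\ell=0$. For any other pair we choose $\ell\ge0$ and $K\in[2^\beta,2^{2\beta}]$ with
\begin{equation}
\label{eq:cap}
2^{(3s-3)/N}\tbinom sc\le K2^{\beta\ell}\le2^{(3s-2)/N}\tbinom sc .
\end{equation}
To do so, compute a number $\Lambda$ within $1/(10N)$ of $\log\binom sc+(3s-2.5)/N$, using Lemma~\ref{lem:numeric} in Section~\ref{sec:numeric}. Let $\ell=\lfloor\Lambda/\beta\rfloor-1$, and let $K\in[2^\beta,2^{2\beta}]$ be an integer within $1$ of $2^{\Lambda-\beta\ell}$. This rounding has relative error at most $N^{-4}$, so \eqref{eq:cap} holds, and \eqref{eq:ell} follows. The right inequality of \eqref{eq:cap} is also true for small pairs with $s\ge1$.

If $s_0=0$ or $s_1=0$, then $e=0$ and we keep the spill of the other part. Assume $s_0,s_1\ge1$. Write $K,K_0,K_1$ for the three spill ranges, and let $f(z)=\binom{s_0}z\binom{s_1}{c-z}/\binom sc$. We will define disjoint intervals $I_z\subseteq[0,K)$, depending only on $s_0,s_1,c$, such that
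\begin{equation}
\label{eq:fit}
K_0K_1\le|I_{c_0}|\,2^{\beta e}.
\end{equation}
If $(s,c)$ is small, then both parts are small, $e=0$, and $f$ has at most $\beta+1$ nonzero values. We use consecutive intervals of length exactly $Kf(z)$.

Otherwise \eqref{eq:cap} gives $K_0K_1\le2^{-1/N}f(c_0)K2^{\beta e}$. If $e<0$, the right side is less than $2^\beta$. But then some part has $\ell(s_i,c_i)>0$ and so $K_i\ge2^\beta$, a contradiction. Hence $e\ge0$. Let $\delta=N^{-3}$. By Lemma~\ref{lem:numeric} we can compute a value $\Phi(z)$ within $\delta$ of $\sum_{y<z}f(y)$, where we take $\Phi(0)=0$ and $\Phi(c+1)=1$. Set
\[
G(z)=\left\lfloor K\,\frac{\Phi(z)+4\delta z}{1+8\delta N}\right\rfloor,\qquad I_z=[G(z),G(z+1)).
\]
Then $G(0)=0$ and $G(c+1)\le K$. Since $K\ge N^4$,
\[
G(z+1)-G(z)\ge K\frac{f(z)+2\delta}{1+8\delta N}-1\ge\frac{Kf(z)}{1+8/N^2}\ge2^{-1/N}Kf(z).
\]
Thus $G$ is monotone and \eqref{eq:fit} holds.

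In both cases we divide $\xi_0K_1+\xi_1$ by $|I_{c_0}|$. The remainder selects $\xi$ in $I_{c_0}$. The quotient is smaller than both $2^{\beta e}$ and $2^{4\beta}$, and it is written to the cells. To decode, we find the interval that contains $\xi$ by binary search and undo the division.
\end{proof}

Adding or removing one bit changes $\binom sc$ by a factor of at most $N$. By \eqref{eq:ell} it changes $\ell(s,c)$ by $O(1)$.

\section{Data Structure for a Known Set of Keys}
\label{sec:keys}
Let $X$ be a set of at most $N$ keys, each of $\kappa=O(\log N)$ bits. For a bit string $y$ of length at most $\kappa$, the \emph{profile of $X$ along $y$} gives, for every prefix of $y$, the number of keys that start with this prefix. Profiles of multisets are defined in the same way. The data structures of this section store a function on $X$ without storing $X$. The caller supplies the profiles of the current set $X$ that they need.

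\begin{lemma}
\label{lem:bits}
A function $g:X\to\{0,1\}$ with $c$ ones can be stored in $\log\binom{|X|}c+O(\log N)$ bits so that the following operations are fast. Given the profile of $X$ along $y$, we can compute the profiles of $g^{-1}(0)$ and $g^{-1}(1)$ along $y$. Given the profile of $X$ along a key $x$, we can add $x$ to $X$ with a specified value, or remove $x$ from $X$.
\end{lemma}
\begin{proof}
For a prefix $p$, let $s_p$ be the number of keys that start with $p$, and let $c_p$ be the number of ones among them. We assign to $p$ a spill and an array of $\ell(s_p,c_p)$ cells. If $|p|=\kappa$, the spill is $0$ and the array is empty. Otherwise we apply Lemma~\ref{lem:spill} to the spills of $p0$ and $p1$. This gives the spill of $p$ and the first $\min(e,4)$ cells of an \emph{extra} array of $e$ cells; its other cells are arbitrary. We interleave the arrays of $p0$ and $p1$, and interleave the result with the extra array. We store only the two counts, the spill, and the array of the empty prefix. The space bound follows from \eqref{eq:ell}.

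A query descends along $y$. At a prefix $p$ we know $c_p$ and the spill, and the profile gives $s_{p0}$ and $s_{p1}$. Lemma~\ref{lem:spill} yields $c_{p0}$ and $c_{p1}$, and hence the lengths of the three arrays. We read at most four extra cells through the nested bijections and obtain the spills of both children.

An update first descends along $x$. It adjusts the counts on this path, and recomputes the spills and the extra cells bottom-up. Prefixes that branch off the path keep their spills and arrays. Regard these arrays and the extra arrays of the path as the leaves of a nested interleaving. It has $O(\kappa)$ nodes, all its lengths are known, and each length changes by $O(1)$. We perform a relocation and write the new extra cells.
\end{proof}

For longer values we arrange several copies of this data structure like the levels of a wavelet tree~\cite{GGV03}. Part (c) below is what will make pointers free.

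\begin{lemma}
\label{lem:words}
A function $g:X\to\{0,1\}^a$, where $a\le\beta$, can be stored in $a|X|+\polylog N$ bits so that the following operations are fast.
\begin{itemize}
\item[(a)] Given the profile of $X$ along $x$: return $g(x)$, add $x$ with a specified value, or remove $x$.
\item[(b)] Given a fast procedure for the profiles of $X$: find a key with a specified value.
\item[(c)] With no help from the caller: compute any profile of the multiset of values of $g$.
\end{itemize}
\end{lemma}
\begin{proof}
For $0\le i<a$, let $X^i$ consist of the concatenations $g(x)[1..i]\,x$ for $x\in X$. A data structure $D_i$ from Lemma~\ref{lem:bits} maps this key to the bit $g(x)[i+1]$. It takes at most $|X|+O(\log N)$ bits.

Fix strings $v$ and $y$. Let $n(i,j)$ be the number of $x\in X$ such that $g(x)$ starts with $v[1..i]$ and $x$ starts with $y[1..j]$. The row $n(0,\cdot)$ is the profile of $X$ along $y$. The profile of $X^i$ along $v[1..i]\,y$ is
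\[
n(0,0),\,n(1,0),\ldots,n(i,0),\,n(i,1),\ldots,n(i,|y|).
\]
Given this profile, $D_i$ returns the row $n(i+1,\cdot)$. So the whole table is computed with one query to each $D_i$.

For (c) we take $y$ empty; the first row is then the stored number $|X|$. To evaluate $g(x)$ we take $y=x$ and choose each bit $v[i+1]$ so that $n(i+1,\kappa)=1$. For an update we first compute the table for $y=x$ and the value $v$ of $x$, and then update every $D_i$. For (b) we extend $y$ one bit at a time, keeping $n(a,|y|)>0$.
\end{proof}

\section{Splitting and Joining Memory}
\label{sec:memory}
A \emph{block} is an array of cells whose length is a power of two.

\begin{lemma}
\label{lem:blocks}
A collection of few blocks with $m\le N$ cells in total can be stored in $\beta m+\polylog N$ bits so that the following operations are fast: create, read, or destroy a block of one cell; concatenate two blocks of equal length; cut a block into its two halves.
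\end{lemma}
\begin{proof}
We view a block of $2^h$ cells as a perfect binary tree of height $h$. The \emph{value} of an inner node is the content of the first cell in its right subtree. Every cell of a block, except the first, supplies the value of exactly one inner node.

An inner node is \emph{repeated} if another node of the same height, in any block, has the same value. Otherwise it is \emph{solitary}. The repeated nodes of each height have distinct serial numbers of $\log N$ bits. The \emph{name} of a solitary node is $0$ followed by its value. The name of a repeated node is $1$ followed by its serial number, padded with zeros to $\beta+1$ bits. Let $V_j$ be the set of names of the nodes of height $j\ge1$.

For each block we store explicitly its height, its first cell, and, if $h\ge1$, the name of its root. For each $j\ge1$ we keep two data structures.

The data structure $\cD_j$ stores the function on $X_j=V_{j+1}\times\{0,1\}$ that maps a node and a direction to the name of the child. The first bit of this name is stored by Lemma~\ref{lem:bits}, and it divides $X_j$ into two parts. On one part we store the values of the solitary children by Lemma~\ref{lem:words} with $a=\beta$. On the other part we store the serial numbers of the repeated children by Lemma~\ref{lem:words} with $a=\log N$.

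The table $T_j$ describes the repeated nodes of height $j$ with ordinary pointers. It has one record for each of their distinct values, and these records form a balanced search tree. It also has one record for each repeated node. The nodes with a common value form a balanced tree that hangs from the record of that value. All node records also form a search tree on serial numbers, with subtree sizes, so that an unused number can be found fast. All links are two-way, and each record has $O(1)$ of them. The records of each kind are bit-packed in an array, and a deleted record is replaced by the last one.

\paragraph{Space Usage.}
Suppose that $r$ nodes of height $j$ are repeated. They have at most $r/2$ distinct values. Hence $T_j$ takes $r(\beta/2+\gamma_0\log N)+O(\log N)$ bits, where the constant $\gamma_0$ does not depend on $\gamma$. In $\cD_j$, the first bits take at most $r\log N$ bits and so do the serial numbers, up to an additive $\polylog N$. We fix $\gamma\ge2\gamma_0+4$. Then a repeated node costs at most $\beta$ bits in total. A solitary node also costs at most $\beta$ bits. There are at most $m$ inner nodes and few components, so the space bound follows.

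\paragraph{Queries.}
We must supply the profiles that $\cD_j$ needs. Every node of height $j+1$ is either a root, whose name is explicit, or has its name stored exactly once in $\cD_{j+1}$. Hence Lemma~\ref{lem:words}(c) gives the profiles of $V_{j+1}$, and thus those of $X_j$. This step does not use the domain of $\cD_{j+1}$, so there is no recursion over the heights. The profiles of the two parts of $X_j$ then come from Lemma~\ref{lem:bits}. Therefore, given the name and the height of a node, we can find its value, its children, and its parent fast. We can also test fast whether a value occurs at a given height.

\paragraph{Updates.}
A concatenation creates one root of some height $j$, whose value is the first cell of the second block. Cutting a block removes one root of some height $j$, whose value becomes the first cell of the right half. In both cases at most one other node of height $j$ changes between solitary and repeated, and so gets a new name. Its old name occurs in at most two keys of $\cD_{j-1}$, and once more either as a value in $\cD_j$ or as an explicit root. No other name changes, because the name of a node does not involve the names of its children.

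Thus the operation amounts to $O(1)$ additions and removals of keys in $\cD_{j-1}$ (if $j\ge2$) and $\cD_j$, and $O(1)$ changes to $T_j$ and to the explicit data. Before modifying anything, we determine all these changes and compute the profiles of the affected domains along the $O(1)$ keys involved. Then we make the changes one at a time, adjusting the saved profiles after each. Lemmas~\ref{lem:bits} and~\ref{lem:words}(a) need no other profiles. Blocks of one cell are entirely explicit.
\end{proof}

A \emph{segment} of length $\ell$ consists of one block of $2^h$ cells for every power $2^h$ in the binary expansion of $\ell$. We combine segments in the way binomial queues are melded~\cite{Vui78}.

\begin{lemma}
\label{lem:segments}
A collection of few segments of total length $m\le N$ can be stored in $\beta m+\polylog N$ bits so that the following operations are fast: create, read, or destroy a segment of length one; \emph{join} segments of lengths $\ell_0$ and $\ell_1$ into one of length $\ell_0+\ell_1$; \emph{split} any segment of length $\ell_0+\ell_1$ into segments of lengths $\ell_0$ and $\ell_1$. For fixed $\ell_0$ and $\ell_1$, join and split are inverse bijections on the contents.
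\end{lemma}
\begin{proof}
A join follows the binary addition of $\ell_0$ and $\ell_1$. For $h=0,1,\ldots$ we have at most three blocks of length $2^h$: one from each segment and a carry, in this order. If there are at least two, we concatenate the first two to form the next carry. The remaining block, if any, goes to the result. This schedule depends only on $\ell_0$ and $\ell_1$. A split runs it backwards, cutting blocks into halves.
\end{proof}

A join does not preserve the order of the cells. We only need that it can be undone.

\section{Compressed Data Structure for Binary Sequences}
\label{sec:binary}
Let $S$ be a binary string with $n_1$ ones. We store $S'=1S0$, which has length $n'=n+2$ and $n_1'=n_1+1$ ones. Besides insertions and deletions we support a \emph{move}, which cuts out a substring of $S$ and pastes it at another position.

\paragraph{Trees.}
Cutting $S'$ in the middle of every occurrence of $01$ divides it into \emph{atoms} $1^{x+1}0^{y+1}$ with $x,y\ge0$. The \emph{coin} of an atom is $(x+y)\bmod2$. We will see that coins behave like nearly fair bits, whatever the density of ones is. The shapes of our trees will encode the coins.

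Let $R=3\log N$. A \emph{stub} is a string $0^d$ or $0^d1$ with $0\le d\le R$. The \emph{patterns} are the strings
\[
0^d1\quad(0\le d\le R),\qquad\qquad u0^R\ \text{ and }\ u1^R\quad(u\text{ a stub}).
\]
A \emph{phrase} is a pattern followed by one arbitrary bit, which we denote by $*$. A bit string is \emph{complete} if it ends with $01*$, $0^R*$, or $1^R*$.

\begin{lemma}
\label{lem:parse}
(a) Every bit string is a sequence of phrases followed by a stub. (b) Every complete string is a sequence of phrases. (c) For every string $w$ and all phrases $v_1,\ldots,v_R$, one of the strings $wv_1\cdots v_j$, $1\le j\le R$, is complete.
\end{lemma}
\begin{proof}
(a) A string that is not a stub starts with $0^{R+1}$ or with $0^d1*$ for some $d\le R$. Both are phrases; remove this phrase and repeat.

(b) For a string $w0^R*$ or $w1^R*$, apply (a) to $w$. The stub and the last $R+1$ bits form a phrase. For a string $w01*$, apply (a) to $w0$. The stub has the form $0^d$, and $0^d1*$ is a phrase.

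(c) Every phrase other than $1*$ is complete. So if the claim fails, each $v_j$ has the form $1*$ and is not preceded by $0$. Then $v_1\cdots v_R=1^{2R-1}*$, which is complete.
\end{proof}

We consider ordered trees whose leaves are atoms, all at the same depth. The coin of an inner node is the coin of its last child. A tree is \emph{valid} if the coins of the children of every inner node form a phrase. The pattern of this phrase is the \emph{pattern of the node}. Degrees lie between $2$ and $2R+2$, so heights are at most $\log N$. We maintain a sequence of valid trees whose leaves, from left to right, are the atoms of $S'$.

There are two basic steps. \emph{Opening} a root replaces its tree with the subtrees of its children. \emph{Grouping} gives a new parent to consecutive roots of equal height whose coins form a phrase.

\begin{lemma}
\label{lem:balance}
A sequence of $t$ valid trees can be turned into a sequence of at most $(R+1)(\log N+1)$ valid trees by $t\polylog N$ openings and groupings. The steps are chosen in $(t\log N)^{O(1)}$ time from the heights and coins of the current roots, and no node created by a grouping is opened.
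\end{lemma}
\begin{proof}
We work in phases $h=0,1,\ldots,\log N$. A prefix of the sequence is \emph{active}; initially all trees are. At the start of phase $h$ all active trees have height at least $h$. While some active root has height $h$, let $W$ be the leftmost maximal run of consecutive active roots of height $h$, and apply the first rule that fits.
\begin{enumerate}
\item If the coins of $W$ form a complete string, group all of $W$ by Lemma~\ref{lem:parse}(b).
\item If no active tree follows $W$, group $W$ by Lemma~\ref{lem:parse}(a), and make the at most $R+1$ trees of the stub inactive.
\item Otherwise open the root that follows $W$, then its first child, and so on, until roots of height $h$ appear. They extend $W$ by one phrase, after which $W$ may merge with the next run.
\end{enumerate}
Rule 2 is applied at most once in each phase, and no tree is active after the last phase. This bounds the final number of trees. In phase $h$ we open only nodes that have height above $h$ and lie to the right of $W$. A new node either has height at most $h$ or lies to the left of $W$, so it is not opened.

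To count the steps, call two adjacent active trees a \emph{descent} if the left one is taller. No rule increases the number of descents. Indeed, an opening in Rule 3 follows a root of height $h$ and produces roots of equal height at least $h$; there is a descent after them only if there was one after their parent. Rules 1 and 2 raise $W$ to height $h+1$ while its active neighbors have height at least $h+1$. So there is no descent after it, and a descent before it was already present.

Hence there are always fewer than $t$ descents. Every run of height $h$, except one at the very beginning, is preceded by a descent, so a phase starts with at most $t$ runs. By Lemma~\ref{lem:parse}(c), after at most $R$ applications of Rule 3 the run $W$ is grouped or merges with the next run. Thus a phase makes at most $tR\log N$ openings. An opening adds $O(R)$ roots and a grouping removes at least one, which bounds the number of groupings.
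\end{proof}

\paragraph{Encoding.}
Number the patterns $\pi_1,\ldots,\pi_P$, where $P=O(\log N)$. Let $x_i$ and $y_i$ be the binary digits of the numbers $x$ and $y$ of an atom, so that its coin is $x_0\oplus y_0$. We describe the subtree of a node $v$ by $O(\log^2N)$ bit strings, the \emph{channels} of $v$. Each channel has one bit for each of certain nodes of the subtree, from left to right. The channels are ordered as follows.
\begin{enumerate}
\item For $h=\log N,\ldots,1$ and $i=1,\ldots,P$, channel $(h,i)$ has a bit for each node of height $h$ whose pattern is not among $\pi_1,\ldots,\pi_{i-1}$. The bit is $1$ if the pattern is $\pi_i$.
\item For $a=0,1$, one channel lists $x_0$ for the atoms with coin $a$.
\item For $1\le i<\log N$, one channel lists $x_i$ and one lists $y_i$ for all atoms.
\end{enumerate}
This order has the following property.
\begin{quote}
$(\star)$ The length of a channel of $v$ can be computed fast from the height and coin of $v$ and the numbers of ones in the earlier channels of $v$.
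\end{quote}
To see this, note that the ones in channel $(h,i)$ count the nodes of height $h$ with pattern $\pi_i$, and that each of them has $|\pi_i|+1$ children. This gives the number of nodes on each level, and so the lengths of the channels of the first and third kind. Next, for each atom consider the highest node of the subtree whose last leaf is that atom. It has the same coin as the atom, and it is either $v$ or a child that is not the last one. This correspondence is a bijection. Hence the coins of the atoms are exactly the coin of $v$ together with the bits of the patterns of all inner nodes. This gives the lengths of the channels of the second kind.

The lengths and numbers of ones of all channels also determine the sums of $x$ and of $y$ over the atoms below $v$. So they determine how many ones and zeros of $S'$ lie below $v$.

A channel with $s$ bits and $c$ ones is represented by a \emph{parcel}, which consists of the pair $(s,c)$, a spill less than $K(s,c)$, and a segment of length $\ell(s,c)$. For $s\le1$ the spill is $0$ and the segment is empty. One more segment, the \emph{pool}, holds unused cells with arbitrary contents.

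We \emph{pack} two parcels into a parcel for the concatenation as follows. We apply Lemma~\ref{lem:spill} to their spills and join their segments. We split off $e-\min(e,4)$ cells from the pool and join them to the result. Then, $\min(e,4)$ times, we split off one cell from the pool, overwrite it with a cell produced by Lemma~\ref{lem:spill}, and join it to the result. Given the length $s_0$ of the first part, we can \emph{unpack}. The spill yields $c_0$, and hence the lengths of all segments involved. We undo the joins, recover the two spills, and return $e$ cells to the pool. Both procedures use $O(1)$ operations of Lemma~\ref{lem:segments}, however large $e$ is.

The representation of a node consists of its height, its coin, and one parcel for each channel. The channels of a leaf have at most one bit. For an inner node of height $h$ this is also true of the channels $(h',i)$ with $h'\ge h$, and these channels are empty in its children. Every other channel is the concatenation of the channels of the children, and its parcel is obtained by packing their parcels from right to left. This shows how to carry out a grouping fast.

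To open a node of height $h$, we read its pattern from the channels $(h,i)$. The pattern and the coin of the node give the number of children and their coins. Then we process the channels in order. By $(\star)$ we know the length of the current channel in every child. So we can unpack its parcel completely, which reveals its number of ones in every child. Thus opening is fast too.

We store only the representations of the roots. Their segments and the pool are kept in one data structure of Lemma~\ref{lem:segments}, and everything else is explicit.

\paragraph{Space Usage.}
The next lemma shows that the choice of trees does not matter.

\begin{lemma}
\label{lem:space}
For every sequence of valid trees on the atoms of $S'$, the parcels of the roots contain at most $m=\ell(n',n_1')+3$ cells in total.
\end{lemma}
\begin{proof}
Let $p=n_1'/n'$ and $q=1-p$; both are positive. For the analysis only, let $x$ and $y$ be independent with $\Pr[x]=qp^x$ and $\Pr[y]=pq^y$. An atom then has probability $p^{x+1}q^{y+1}$, and the product over the atoms of $S'$ is $2^{-n'H_0(S')}$. Since
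\[
qp^x=\prod_{i\ge0}\frac{p^{2^ix_i}}{1+p^{2^i}},
\]
and likewise for $y$, all binary digits of $x$ and $y$ are independent. The coin is $1$ with probability
\[
\frac{p+q}{(1+p)(1+q)}=\frac1{2+pq}\in\Big[\frac49,\frac12\Big].
\]
Let $\mu(w)$ be the probability that $|w|$ independent coins spell $w$, and let $Z=\sum_i\mu(\pi_i)$. The patterns $0^d1$ form a prefix-free set. There are at most $4(R+1)$ other patterns, each of length at least $R$. Hence
\[
Z\le1+4(R+1)(5/9)^R\le1+1/N .
\]

We assign to every channel a probability $\theta$ for the bit $1$, and $1-\theta$ for the bit $0$. For channel $(h,i)$ we take $\theta=\mu(\pi_i)/\sum_{j\ge i}\mu(\pi_j)$. For the second kind we take the probability that $x_0=1$ given the coin $a$. For the third kind we take the probability that the digit is $1$. The bits contributed by an inner node with pattern $\pi$ then have probabilities with product $\mu(\pi)/Z$. For the bits contributed by an atom, the product is at least the probability of the atom divided by that of its coin.

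As we saw in the proof of $(\star)$, the bits of all patterns are the coins of distinct atoms. So the product of $\mu(\pi)$ over the inner nodes is at least the product of the probabilities of the coins of all atoms. There are fewer than $N$ inner nodes. Therefore the product $\Pi$ of the probabilities of all bits in all channels of the roots satisfies
\[
\Pi\ge(1+1/N)^{-N}\,2^{-n'H_0(S')}\ge\tfrac13\,2^{-n'H_0(S')}.
\]
Every channel satisfies $\binom sc\theta^c(1-\theta)^{s-c}\le1$. We sum over the channels of all roots, and use \eqref{eq:ell} and the standard bound $2^{n'H_0(S')}\le(n'+1)\binom{n'}{n_1'}$:
\[
\beta\sum\ell(s,c)\le\sum\log\tbinom sc\le\log\frac1\Pi\le\log\tbinom{n'}{n_1'}+\log(3(N+1))\le\beta\,\ell(n',n_1')+3\beta.\qedhere
\]
\end{proof}

Between operations we keep exactly $m$ cells in the parcels and the pool together. By Lemma~\ref{lem:segments} and \eqref{eq:ell}, the space usage is at most $\log\binom{n'}{n_1'}+\polylog N=\log\binom n{n_1}+\polylog N$ bits.

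\paragraph{Queries.}
We know how many zeros and ones lie below each root. We find the root that contains the required position or occurrence, open it, and continue among its children until we reach an atom. The answer follows from this atom and the counts to its left. Then we undo the openings by groupings, in reverse order.

\paragraph{Updates.}
An insertion, a deletion, or a move cuts $S'$ at $O(1)$ places, adds or drops at most one bit, and concatenates the pieces in some order. We open the paths to the atoms that contain a bit adjacent to a cut, so that these atoms become roots. Every other atom keeps its neighboring bits, so it remains an atom, and no other tree contains a cut. We reorder the trees as required and replace the $O(1)$ isolated atoms with the $O(1)$ atoms that their bits form in the new string. Now we have $O(\log^2N)$ valid trees, and we apply Lemma~\ref{lem:balance}.

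We postpone the packing for the groupings until all openings are done. This is possible because new nodes are never opened, and their heights and coins are known without packing. Unpacking only returns cells to the pool. Before packing we add cells to the pool if $m$ has grown. During packing the number of cells outside the pool never decreases, since $e\ge0$, and by Lemma~\ref{lem:space} it ends at no more than the new value of $m$. Hence the pool always has enough cells. Finally we remove cells from the pool if $m$ has decreased. An update changes $m$ by $O(1)$, and only few segments exist at any moment.

The empty string is represented by one atom and a pool of three cells, so initialization is fast as well. We have proved our main result.

\begin{theorem}
\label{thm:binary}
A binary string of length $n\le N$ with $n_1$ ones can be maintained deterministically in $\log\binom n{n_1}+\polylog N\le nH_0+\polylog N$ bits, including workspace. Queries $\acc$, $\ra$, and $\sel$, insertions, deletions, and moves of substrings take $\polylog N$ worst-case time.
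\end{theorem}

\section{Compressed Data Structure for Arbitrary Alphabets}
\label{sec:sigma}
Write the symbols $0,\ldots,\sigma-1$ with $\lceil\log\sigma\rceil$ bits. The wavelet tree~\cite{GGV03} has a binary string $B_u$ for each proper prefix $u$ of a symbol. This string lists the next bit of all symbols of $S$ that start with $u$. A query, insertion, or deletion on $S$ reduces to $O(\log\sigma)$ operations on these strings, and $\sum_u|B_u|H_0(B_u)=nH_0(S)$. If we store each $B_u$ by Theorem~\ref{thm:binary}, we use $nH_0(S)+\sigma\polylog N$ bits.

To avoid the factor $\sigma$, we concatenate the strings $B_u$ of each depth in lexicographic order of $u$. The interval occupied by a child is computed from the interval of its parent by two rank queries, so no pointers are needed. Let $\sigma_u$ be the number of alphabet symbols that start with $u$, and give a bit $a$ of $B_u$ the probability $\sigma_{ua}/\sigma_u$. At each depth this probability is $1/2$ for all prefixes except possibly the last one. We use two instances of Theorem~\ref{thm:binary} for each depth, one for the last prefix and one for all the others. Within an instance all bits have the same distribution, so its zero-order entropy is at most the sum of $\log(\sigma_u/\sigma_{ua})$ over its bits. For each symbol of $S$ these terms add up to $\log\sigma$.

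\begin{theorem}
\label{thm:sigma}
A string of length $n\le N$ over an alphabet of size $\sigma\le N^{O(1)}$ can be maintained deterministically in $nH_0+\sigma\polylog N$ bits, or in $n\log\sigma+\polylog N$ bits. Queries $\acc$, $\ra$, and $\sel$, insertions, and deletions take $\polylog N$ worst-case time.
\end{theorem}

\subsection{High-Order Entropy}
Now let $\sigma$ and $k\ge1$ be constants. We store the first $k$ symbols of $S$ explicitly. For every \emph{context} $A$, that is, every string of length $k$, we store $S_A$ by Theorem~\ref{thm:sigma}. This takes $nH_k(S)+\polylog N$ bits.

For $k\le i\le n$, let $u_i(A)$ be the number of positions in $(k,i]$ that are preceded by $A$. It suffices to compute the vector $u_i$ fast. For $i>k$, the context of position $i$ is the $A$ with $u_i(A)>u_{i-1}(A)$, and $S[i]=S_A[u_i(A)]$. A rank query adds the values $\ra_a(u_i(A),S_A)$ to the count in the first $k$ symbols, and select is a binary search on rank. An update at position $i$ affects the symbols or contexts of $O(k)$ consecutive positions. Those with context $A$ are consecutive in $S_A$ and start after position $u_{\max(i-1,k)}(A)$. So we make $O(k)$ updates to the strings $S_A$.

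We compute $u_i$ by moving tokens between contexts. The argument uses the order-independence of such processes~\cite{DF91} and a nested binary search, an idea also used for the ARRIVAL problem~\cite{GHH21}. A \emph{step from $A$} reads the next unread symbol $a$ of $S_A$ and moves one token from $A$ to $A[2..k]a$. A \emph{configuration} gives the number of tokens and the number of symbols read at each context. A single token that starts at $S[1..k]$ follows $S$, and after $i-k$ steps the numbers of symbols read are $u_i$. Any number of steps from one context can be simulated with $O(\sigma)$ rank queries.

To \emph{settle} a set $Q$ of contexts is to make steps from contexts of $Q$ that have a token and an unread symbol, for as long as possible. Steps from different contexts commute and do not disable each other, so the result does not depend on their order. We compute it recursively. Choose $A\in Q$. Let $\chi_t$ be the result of forcing $t$ steps from $A$, even if its token count becomes negative, and then settling $Q\setminus\{A\}$. By commutativity, $\chi_{t+1}$ is also obtained from $\chi_t$ by forcing one step from $A$ and settling $Q\setminus\{A\}$. Only one token moves in this process, so the count at $A$ drops by $0$ or $1$. Hence settling $Q$ gives $\chi_t$ for the least $t$ at which $A$ has no token or no unread symbol, and this $t$ is found by binary search. In total we make $O(\log N)^{|Q|}$ rank queries.

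Suppose now that the single token is at $A$ and has made fewer than $i-k$ steps. Let $Q$ be the set of all contexts. For $t$ up to the number of unread symbols of $S_A$, the configuration $\chi_t$ is the one at the $t$-th return of the token to $A$, or at the end of its walk. By binary search we advance to the last $\chi_t$ in which at most $i-k$ symbols have been read. If fewer than $i-k$ have been read, we make one more step and repeat from the new context. The token does not return to $A$ within its first $i-k$ steps, so there are at most $\sigma^k$ repetitions.

\begin{theorem}
\label{thm:hk}
For constant $\sigma$ and $k$, a string of length $n\le N$ can be maintained deterministically in $nH_k+\polylog N$ bits. Queries $\acc$, $\ra$, and $\sel$, insertions, and deletions take $(\log N)^{O(\sigma^k)}=\polylog N$ worst-case time.
\end{theorem}

\section{$O(\log n/\log\log n)$-Time Data Structure}
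\label{sec:opt}
Let $L=2^{\lceil\log^\alpha N\rceil}$ for a small constant $\alpha>0$, and suppose that $\sigma\le L$. We divide $S$ into $O(N/L^4)$ \emph{chunks} of $O(L^4\log N)$ consecutive symbols each. Section~\ref{sec:chunks} shows how to maintain this division. Every chunk is stored by Theorem~\ref{thm:sigma} or Theorem~\ref{thm:hk}, with $L^5$ in place of $N$. An operation on a chunk takes $\polylog L$ time, which is $O(\sqrt{\log N})$ if $\alpha$ is small enough.

We use three known data structures, in which $t\le N$.
\begin{itemize}
\item A list of $t\ge\sqrt N$ non-negative integers of $O(\log N)$ bits can be kept in $O(t\log N)$ bits so that prefix sums, searches by prefix sum, changes by $\pm1$, and insertions and deletions of zeros take $O(\log N/\log\log N)$ time~\cite[Lemma 1]{NS14}. We pad shorter lists with zeros.
\item A list of $t$ entries can be kept in $O(t\log N)$ bits, plus a table of $O(\sqrt N)$ bits, so that finding the $i$-th entry, finding the index of an entry, insertions, and deletions take the same time~\cite[Section A.2 of the full version]{MN15}.
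\item Any $t$ arrays of at most $M$ bits each can share one memory with $O(t\sqrt{M\log N}+t\log N)$ extra bits, so that accessing a word and resizing an array by a word take constant time~\cite[Remark 5.2]{LLYZ23}; see also~\cite[Section 2]{BHKLZ26}.
\end{itemize}
One list of integers holds the lengths of the chunks. For each symbol $a$, another holds the number of occurrences of $a$ in each chunk. The second data structure maps indices to chunks and back. Space for all these lists is reserved in advance. The third data structure holds the memories of the chunks.

A query locates its chunk by a search in one list, is answered inside the chunk, and adds a prefix sum if necessary. An update changes one chunk and two lists. Each chunk accounts for $(\sigma+L^2)\polylog N=O(L^3)$ bits beyond its entropy, which gives $O(N/L)$ bits in total. Finally, $|T|H_0(T)$ is superadditive under concatenation. For every context $A$, the strings $C_A$ of the chunks $C$ are disjoint substrings of $S_A$. Hence $\sum_C|C|H_k(C)\le nH_k(S)$ for every $k\ge0$.

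\begin{theorem}
\label{thm:opt}
There is a constant $\alpha>0$ such that a string of length $n\le N$ over an alphabet of size $\sigma\le2^{\log^\alpha N}$ can be maintained deterministically in $nH_0+O(N/2^{\log^\alpha N})$ bits. Queries $\acc$, $\ra$, and $\sel$, insertions, and deletions take $O(\log N/\log\log N)$ worst-case time. For constant $\sigma$ and $k$ the same holds with $nH_k$ in place of $nH_0$, where $\alpha$ depends on $\sigma$ and $k$.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{BHKLZ26}
G.~E. Blelloch, Y.~Hu, W.~Kuszmaul, T.~Li, and R.~Zhou.
Dynamic entropy-encoded arrays in $O(1)$ time with nearly optimal space.
In {\em Proc. 67th FOCS}, 2026. arXiv:2608.06066.

\bibitem{DF91}
P.~Diaconis and W.~Fulton.
A growth model, a game, an algebra, Lagrange inversion, and characteristic classes.
{\em Rend. Sem. Mat. Univ. Politec. Torino}, 49(1):95--119, 1991.

\bibitem{Dom26}
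G.~M. Domingues.
Compressing dynamic fully indexable dictionaries in word-RAM.
arXiv:2603.23119, 2026.

\bibitem{FS89}
M.~Fredman and M.~Saks.
The cell probe complexity of dynamic data structures.
In {\em Proc. 21st STOC}, pages 345--354, 1989.

\bibitem{GHH21}
B.~G\"artner, S.~Haslebacher, and H.~P. Hoang.
A subexponential algorithm for ARRIVAL.
In {\em Proc. 48th ICALP}, 2021.

\bibitem{GGV03}
R.~Grossi, A.~Gupta, and J.~S. Vitter.
High-order entropy-compressed text indexes.
In {\em Proc. 14th SODA}, pages 841--850, 2003.

\bibitem{HM10}
M.~He and J.~I. Munro.
Succinct representations of dynamic strings.
In {\em Proc. 17th SPIRE}, pages 334--346, 2010.

\bibitem{KLZ25}
W.~Kuszmaul, J.~Liang, and R.~Zhou.
Succinct dynamic rank/select: Bypassing the tree-structure bottleneck.
arXiv:2510.19175, 2025.

\bibitem{LLYZ23}
T.~Li, J.~Liang, H.~Yu, and R.~Zhou.
Dynamic ``Succincter''.
In {\em Proc. 64th FOCS}, 2023. arXiv:2309.12950.

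\bibitem{LLYZ23b}
T.~Li, J.~Liang, H.~Yu, and R.~Zhou.
Tight cell-probe lower bounds for dynamic succinct dictionaries.
In {\em Proc. 64th FOCS}, 2023. arXiv:2306.02253.

\bibitem{MN08}
V.~M\"akinen and G.~Navarro.
Dynamic entropy-compressed sequences and full-text indexes.
{\em ACM Transactions on Algorithms}, 4(3):article 32, 2008.

\bibitem{MSU97}
K.~Mehlhorn, R.~Sundar, and C.~Uhrig.
Maintaining dynamic sequences under equality tests in polylogarithmic time.
{\em Algorithmica}, 17(2):183--198, 1997.

\bibitem{MN15}
J.~I. Munro and Y.~Nekrich.
Compressed data structures for dynamic sequences.
In {\em Proc. 23rd ESA}, 2015. Full version on arXiv, July 2015.

\bibitem{NN14}
G.~Navarro and Y.~Nekrich.
Optimal dynamic sequence representations.
{\em SIAM J. Comput.}, 43(5):1781--1806, 2014.

\bibitem{NS14}
G.~Navarro and K.~Sadakane.
Fully functional static and dynamic succinct trees.
{\em ACM Transactions on Algorithms}, 10(3):article 16, 2014. Numbering as in arXiv:0905.0768.

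\bibitem{Pat08}
M.~P\u{a}tra\c{s}cu.
Succincter.
In {\em Proc. 49th FOCS}, pages 305--313, 2008.

\bibitem{Vui78}
J.~Vuillemin.
A data structure for manipulating priority queues.
{\em Communications of the ACM}, 21(4):309--315, 1978.

\end{thebibliography}

\appendix
\renewcommand\thesection{A.\arabic{section}}

\section{Sums of Binomial Coefficients}
\label{sec:numeric}
The following lemma replaces look-up tables in the proof of Lemma~\ref{lem:spill}.

\begin{lemma}
\label{lem:numeric}
Let $s=s_0+s_1\le N$, $0\le c\le s$, and $f(z)=\binom{s_0}z\binom{s_1}{c-z}/\binom sc$. For every constant $a$, the numbers $\log\binom sc$ and $\sum_{y<z}f(y)$ can be computed fast with additive error at most $N^{-a}$.
\end{lemma}
\begin{proof}
We compute exactly with polynomials whose degrees are $\polylog N$ and whose rational coefficients have $\polylog N$ bits. Two such polynomials can be composed fast. By the formulas for sums of powers, the sum of such a polynomial over an integer interval is a polynomial in the endpoints that can be found fast. We nest these operations only a constant number of times.

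Let $\eps=N^{-a-2}$. For $2^j\le t\le2^{j+1}$ we have
\[
\ln t=(j+1)\ln2-\sum_{i\ge1}\frac{(1-t/2^{j+1})^i}{i},
\]
and the $i$-th term of the series is at most $2^{-i}$. Taking $O(\log N)$ terms and a rational approximation of $\ln2$, we get a polynomial with error at most $\eps/N$. By summation, $\ln(t!)$ is approximated within $\eps$, for integers $0\le t\le N$, by a piecewise polynomial with $O(\log N)$ pieces. This gives $\log\binom sc$. On the support of $f$, the function $\ln f(z)$ is a signed sum of nine logarithms of factorials. So we also get a piecewise polynomial $g$ with $O(\log N)$ pieces and $|g-\ln f|\le9\eps$.

The ratio
\[
\frac{f(z+1)}{f(z)}=\frac{(s_0-z)(c-z)}{(z+1)(s_1-c+z+1)}
\]
is decreasing on the support. Hence $f$ is unimodal, and binary search finds a mode $z^*$, where $f(z^*)\ge1/(N+1)$. On each side of $z^*$ we choose an endpoint as follows. If $g\ge\ln\eps$ at that end of the support, we take the end. Otherwise binary search finds a point with $g\ge\ln\eps$ whose outer neighbor has $g<\ln\eps$. Let $J$ be the interval between the two endpoints. By unimodality, $f\ge\eps/2$ on $J$ and $f\le2\eps$ outside $J$.

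On $J$ we have $|g|=O(\log N)$. Substituting $g$ into the Taylor polynomial of the exponential function of a suitable degree $O(\log N)$ therefore gives a piecewise polynomial within $O(\eps)$ of $f$. We sum it over all $y\in J$ with $y<z$ and ignore the terms outside $J$. The total error is $O(N\eps)\le N^{-a}$.
\end{proof}

\section{Maintaining Chunks in the Background}
\label{sec:chunks}
Let $b=L^4$. We start with one empty chunk and divide the updates into rounds of $b$ updates. During each round we execute two steps.
\begin{description}
\item[Step 1] Let $C$ be a largest chunk at the start of the round. Create an empty chunk after $C$. Transfer the last symbol of $C$ to the front of the new chunk $12b$ times, or until $C$ is empty.
\item[Step 2] If there are now more than $N/b+1$ chunks, take a smallest one; it has fewer than $b$ symbols. Transfer its symbols one by one to an adjacent chunk until it is empty, and remove it. This takes at most $2b$ transfers, counting symbols inserted meanwhile.
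\end{description}
There are never more than $N/b+2$ chunks. A transfer is a deletion and an insertion that leave $S$ unchanged. Creating or removing an empty chunk takes $O(\sigma)$ list operations and $\sigma\polylog L=O(b)$ further time. Thus the work of a round can be spread over its updates with $O(\log N/\log\log N)$ time for each.

A new symbol is inserted into the chunk of one of its neighbors; if $S$ is empty, we use any chunk that is not being created or removed. Hence a chunk stays empty while it is being added to the lists or removed from them. A counter records which lists have been processed, so indices are translated between lists by adding or subtracting one. To find a largest or smallest chunk in constant time, we keep a sorted doubly-linked list of the distinct chunk lengths, each with the list of its chunks. Lengths change by one at a time, so this list is updated in constant time.

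It remains to bound the lengths. Let $\Psi=\sum_{C'}2^{|C'|/(12b)}$, where the sum is over all chunks, and let $\psi$ be its largest term at the start of a round. Apart from Step 1, the chunks receive at most $3b$ symbols during the round.

If $\psi<32$, then every chunk ends the round with at most $63b$ symbols, and $\Psi=O(N)$. If $\psi\ge32$, then $|C|\ge60b$ and Step 1 makes all $12b$ transfers. This halves the term of $C$ and so subtracts $\psi/2$. Receiving $g\le3b$ symbols multiplies a term by $2^{g/(12b)}\le1+g/(12b)$, so the old chunks add at most $\psi/4$ in total. The new chunk has at most $15b$ symbols and adds less than $4$. Hence $\Psi$ decreases.

It follows that $\Psi=O(N)$ at the end of every round. Therefore every chunk has $O(b\log N)$ symbols at all times.

\end{document}
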